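\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\def\titre#1{\par\vspace{2mm}\noindent{\bf #1}\par\nopagebreak\vspace{1mm}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newenvironment{proo}{{\flushleft\bf Proof :}}{\hfill$\square$\vspace{4mm}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}
\def\clA{{\cal A}} \def\clB{{\cal B}} \def\clF{{\cal F}} \def\clH{{\cal H}}
\def\clK{{\cal K}} \def\clL{{\cal L}} \def\clN{{\cal N}} \def\clO{{\cal O}}
\def\clQ{{\cal Q}} \def\clS{{\cal S}}
\def\bbE{{\mathbb E}} \def\bbF{{\mathbb F}} \def\bbP{{\mathbb P}}
\def\bbQ{{\mathbb Q}} \def\bbZ{{\mathbb Z}}

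\begin{document}

\begin{center}
{\bf\Large The second moment of 3-torsion in class groups}
\par\vspace{2mm}
{\bf\Large and the fibre at 3 of a Hurwitz stack}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{6mm}

{\footnotesize\noindent{\bf Abstract}: Let $K$ be any global field of
characteristic~3. We compute the mean square of the order of the 3-torsion in
the relative class groups of the quadratic extensions of $K$, and find the value
predicted by Cohen and Lenstra. No assumption is made on the size of the constant
field. It follows that a positive proportion of these class numbers are divisible
by~3. For $K=\bbF_q(x)$ the result counts the points of the fibre at~3 of the
Hurwitz stack of covers with group $(\bbZ/3\bbZ)^2\rtimes\{\pm1\}$.\par}

\vspace{8mm}

The fibre of a stack of $G$-covers at a prime $p$ dividing $|G|$ cannot be read
off from topology. Romagny~\cite{Ro} described such a fibre completely for the
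one-dimensional family of Potts curves, and found it quite unlike the fibres at
the other primes. One would like to understand these fibres when the number of
branch points grows, and the first thing to ask for is their number of points.

For $G=V\rtimes\{\pm1\}$, with $V$ abelian of odd order and inertia groups of
order~2, this is a classical problem. The points over $\bbF_q$ correspond to
surjections from class groups of quadratic function fields onto~$V$, and the
heuristics of Cohen and Lenstra (\cite{CL}, and \cite{FW} for function fields)
predict the average number of these, called the $V$-moment. The
$\bbZ/3\bbZ$-moment goes back to Davenport and Heilbronn~\cite{DH}; see \cite{DW}
and \cite{BSW} for other global fields. After the work of Ellenberg, Venkatesh and
Westerland~\cite{EVW}, Landesman and Levy~\cite{LL} computed the $V$-moment over
$\bbF_q(x)$ for $q$ prime to $2|V|$ and large in terms of~$V$. Over $\bbQ$, an
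upper bound of the right order for the $(\bbZ/3\bbZ)^2$-moment has been announced
by Pagano (see \cite{TK}, remark~7.1).

The method of \cite{EVW} and \cite{LL} compares the fibre at $p$ with the complex
Hurwitz space. If $p$ divides $|V|$, the Hurwitz space is no longer finite over
the space of branch divisors, and the comparison is lost. Cais, Ellenberg and
Zureick-Brown~\cite{CEZ} proposed a random model for this case, which again leads
to the Cohen--Lenstra distribution. This is not a formality: Garton, Thunder and
Weir~\cite{GTW} showed that the $a$-numbers of hyperelliptic curves in
characteristic~3 do not follow that model.

\vspace{2mm}

Here are our results. Let $q$ be any power of~3, and $K$ the function field of
any curve over~$\bbF_q$. We average over the quadratic extensions $L/K$ whose
discriminant has degree $2n$, and let $n$ tend to infinity; finitely many local
conditions may be imposed on~$L$. Write $A(L)$ for the 3-torsion of the relative
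divisor class group. Then (theorem~\ref{main} and corollary~\ref{proportion}):
\begin{itemize}
\item The average number of surjections $A(L)\to(\bbZ/3\bbZ)^2$ tends to~$1$, and
the average of $|A(L)|^2$ tends to~$6$.
\item The proportion of the $L$ with $A(L)\ne0$ is asymptotically at least
$7/16=0.4375$. The conjectured value is $0.4398\ldots$
\end{itemize}
We also treat the class groups of rings of $\Sigma$-integers. For the ideal class
groups of real quadratic extensions of $\bbF_q(x)$, the mean square is $22/9$, and
the class number is divisible by~3 for a proportion at least $23/144=0.15972\ldots$,
the conjectured value being $0.15981\ldots$ In terms of covers we obtain
(corollary~\ref{hurwitz}):
\begin{itemize}
\item The Hurwitz stack of $(\bbZ/3\bbZ)^2\rtimes\{\pm1\}$-covers of $\bbP^1$ with
$2n$ branch points of index~2 has $(1-q^{-2}+o(1))\,q^{2n}$ points over $\bbF_q$.
\end{itemize}
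The first moment is recovered on the way, with no claim of novelty. The method
does not give the higher moments, hence not the whole distribution, and it is
special to characteristic~3.

The proof uses no \'etale cohomology beyond Weil's bound for Kloosterman sums.
The 3-torsion classes of $y^2=f$ are the solutions $h$ of $C(fh)=h$, where $C$ is
the Cartier operator. This equation is linear in~$f$, a feature of
characteristic~3 already exploited in~\cite{GTW} for the equation $C(fh)=0$. We
therefore fix two solutions $h_1,h_2$ and solve for~$f$. There are essentially as
many equations as unknowns, and this causes two difficulties. First, the pairs for
which the system degenerates must be shown to be rarely consistent. Second, $f$ is
determined by $(h_1,h_2)$ up to a bounded number of choices, so that there is no
room left to make it squarefree. We prove that it is nevertheless equidistributed
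in congruence classes, by means of a bilinear estimate for Kloosterman fractions,
in the spirit of~\cite{DFI}.

\vspace{2mm}

The text is organized as follows. Section~1 translates the problem in terms of
the Cartier operator, and section~2 computes the local densities. In section~3 we
state the counting theorem and dispose of the degenerate solutions. Section~4
contains the equidistribution argument and the end of the proof. In section~5 we
return to class groups and to the Hurwitz stack.

\vspace{2mm}

\emph{Conventions}. We fix $k=\bbF_q$ of characteristic~3 and a nontrivial
additive character $\psi$ of~$k$. The curve $X/k$ is smooth, projective and
geometrically connected, of genus~$\gamma$, with function field $K$ and canonical
sheaf~$\Omega$; its absolute Frobenius is~$F$. At a place $v$ we have the complete
local ring $\clO_v=k_v[\![z]\!]$, with Haar measure of mass~1 and valuation~$\nu$,
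and we put $q_v=|k_v|$. Residues include the trace to~$k$. The integral over a
coset of a compact group is taken for the invariant probability measure, and
$\bbE$ denotes an average. Implied constants may depend on~$X$. We use freely that
a line bundle of degree $j$ has at most $q^{j+1}$ nonzero sections, that there are
$O(1)$ classes of line bundles and $O(q^j)$ effective divisors of degree~$j$, and
that the number $\tau(D)$ of effective divisors $\le D$ is
$O_\epsilon(q^{\epsilon\deg D})$.

\section{Preliminaries on the Cartier operator}

\subsection{Local formulas}

Let $\clO=k_v[\![z]\!]$. We write $F_*\clO$ for the group $\clO$ on which
$a\in\clO$ acts through multiplication by~$a^3$. It is free with basis $1,z,z^2$,
and the Cartier operator is the last coordinate:
$C(u_0^3+u_1^3z+u_2^3z^2)=u_2$. It kills derivatives, the pairing
$(f,u)\mapsto C(fu)$ on $F_*\clO$ is perfect, and
\begin{equation}\label{C}
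C(u)^3=-u'',\qquad C(z^m\clO)=z^{\lfloor m/3\rfloor}\clO .
\end{equation}
Let $r$ be 1 or~2 and $h=(h_i)\in\clO^r$. We put $W(h)=h_1$ if $r=1$. If $r=2$ we put
$$
W(h)=h_1h_2'-h_2h_1',\qquad \Delta(h)=h_1h_2(h_2-h_1)(h_2+h_1).
$$
Let $e(h)=\lfloor\nu(W(h))/3\rfloor$, which is infinite if $W(h)=0$. Finally let
$\Lambda_h:F_*\clO\to\clO^r$ be the linear map $f\mapsto(C(fh_i))_i$.

\begin{lemm}\label{wronskian}
{\rm(i)} If $r=2$, then $C(W(h)u)=\det(h_1,h_2,u)$ in the basis $1,z,z^2$ of $F_*\clO$.

{\rm(ii)} If $W(h)\ne0$, the cokernel of $\Lambda_h$ has length $e(h)$. If moreover
$r=2$, the kernel consists of the $t^3W(h)$ with $t\in z^{-e(h)}\clO$.

{\rm(iii)} Assume that $r=2$ and $\Lambda_h(f)=h$ for some $f\in\clO$. Then
$W(h)\ne0$ if and only if $h_1,h_2$ are independent over~$\bbF_3$, and in this
case $z^{3e(h)}$ divides $\Delta(h)$.
\end{lemm}

\begin{proo}
Write $W=W(h)$. The form $C(Wu)$ is trilinear. It is alternating because
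$Wh_1=(h_1^2h_2)'$, and it takes the value~1 on $(1,z,z^2)$. This proves~(i). The
map $\Lambda_h$ is the transpose of $h:\clO^r\to F_*\clO$, whose maximal minors
generate the ideal $C(W\clO)=z^{e(h)}\clO$. For $r=2$ its kernel has rank one and
contains~$W$, whence~(ii). By~(\ref{C}) the hypothesis of (iii) reads
$(fh_i)''=-h_i^3$. Expanding $h_1(fh_2)''-h_2(fh_1)''$ we get
$$
f'W-fW'=\Delta(h).
$$
If $W=0$ then $\Delta(h)=0$, so $h_1,h_2$ are dependent over $\bbF_3$; the converse
is clear. Since $z^{3e(h)}$ divides both $W$ and $W'$, it divides $\Delta(h)$.
\end{proo}

\subsection{Global formulas}

Let $\clL$ be a line bundle of degree $d$ on~$X$. The bundle $\clF=F_*\clL$ has
rank~3 and degree $d+2\gamma-2$, and $H^0(\clF)=H^0(\clL)$ as groups. For line
bundles $\clA$ and $\clB$, adjunction and the perfect pairing above give
\begin{equation}\label{hom}
\Hom(\clA,\clF)=H^0(\clL\otimes\clA^{-3}),\qquad
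\Hom(\clF,\clB)=H^0(\clB^3\otimes\clL^{-1}\otimes\Omega^{-2}).
\end{equation}
So the invertible subsheaves of $\clF$ have degree $\le d/3$, and its invertible
quotients have degree $\ge d/3-O(1)$.

For $h\in H^0(\clL)^2$, the Wronskian $W(h)$ is a section of $\clL^2\otimes\Omega$
and $\Delta(h)$ is a section of~$\clL^4$. For $h\in H^0(\clL)^r$ with $W(h)\ne0$,
the local integers $e_v(h)$ define the \emph{degeneracy divisor}
$e(h)=\lfloor\frac13\dv W(h)\rfloor$. The map $h:\clO_X^r\to\clF$ is then
injective, and its image has colength $\deg e(h)$ in its saturation.

Now let $M$ be a line bundle and $f\in H^0(M^2)$. With the Cartier operator
$F_*(\Omega\otimes M^3)\to\Omega\otimes M$ we define the $\bbF_3$-vector space
$$
T(M,f)=\{\,h\in H^0(\Omega\otimes M)\ :\ C(fh)=h\,\}.
$$
We choose a generator of $M$ at each place. Together with $dz$, it identifies $f$
and $h$ with elements of $\clO_v$, and the equation with its local form above.
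All estimates will be uniform in these choices.

For $n\ge1$, the quadratic extensions of $K$ with discriminant of degree $2n$ are
the $L=K(\sqrt f)$, where $M$ runs through representatives of $\Pic^n(X)$ and
$f\in H^0(M^2)$ has reduced divisor. Each one is obtained $(q-1)/2$ times. Let
$Y\to X$ be the corresponding double cover. Let $\Sigma$ be a finite, possibly
empty, set of places of $K$ which split in~$L$, and $U\subset Y$ the complement of
its preimage. We put
$$
A_\Sigma(L)=\Pic(U)[3]^-,
$$
where the sign denotes the part on which the involution acts by~$-1$. Thus
$A(L)=A_\emptyset(L)$. When $X=\bbP^1$ and $\Sigma\subset\{\infty\}$, this is all
of $\Pic(U)[3]$.

\begin{lemm}\label{dictionary}
View $f$ as a section of $M(\Sigma)^2$. Then
$|T(M(\Sigma),f)|=3^{|\Sigma|}\,|A_\Sigma(L)|$.
\end{lemm}

\begin{proo}
This is classical for $\Sigma=\emptyset$ (see~\cite{Se}). By Cartier's theorem,
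$g\mapsto dg/g$ identifies $L^\times/L^{\times3}$ with the group of differentials
of $L$ fixed by~$C$. Such a form has at most simple poles, and it is regular on $U$
if and only if the divisor of $g$ on $U$ is divisible by~3. Hence an exact sequence
$$
0\to\clO(U)^\times\otimes\bbF_3\to H^0(U,\Omega_Y)^{C=1}\to\Pic(U)[3]\to0 .
$$
The minus part of the first term has dimension $|\Sigma|$ by the unit theorem. The
anti-invariant forms with at most simple poles above $\Sigma$, and no other pole,
are the $h/\sqrt f$ with $h\in H^0(\Omega\otimes M(\Sigma))$. It remains to note that
$C(h/\sqrt f)=C(fh/(\sqrt f)^3)=C(fh)/\sqrt f$.
\end{proo}

\section{The local densities}

In this section we work in $\clO=\clO_v$. The local solutions $(f,h)$ of
$\Lambda_h(f)=h$ can be measured by fixing $f$ first or by fixing $h$ first, and
we check that the results agree. For $f\ne0$, let $\clK_f$ be the kernel of the
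additive map $\partial_f:\clO\to\clO$, $x\mapsto C(fx)-x$, and $\iota(f)$ the index
of its image.

\begin{lemm}\label{fixedf}
If $\nu(f)\le2j+1$, then $\partial_f(z^{j+1}\clO)\supset z^j\clO$. The group
$\clK_f$ is infinite. We have $\iota(f)=1$ if $\nu(f)\le1$, and $\iota(f)=3$ if
$f\in z^2\clO^{\times2}$.
\end{lemm}

\begin{proo}
By~(\ref{C}) we have $C(fz^{i+1}\clO)\supset z^i\clO$ for all $i\ge j$. Given
$x_0\in z^j\clO$, choose successively $x_i\in z^{j+i}\clO$ with $C(fx_i)=x_{i-1}$.
Then $\partial_f(x_1+x_2+\cdots)=x_0$, which proves the first claim, and the value
of $\iota(f)$ for $\nu(f)\le1$. For $m$ large, $x=z^{3m}/f$ satisfies
$\partial_f(x)=-x$. By the first claim we can add to $x$ an element of higher
valuation so as to land in $\clK_f$; hence $\clK_f$ is infinite. Finally let
$f=z^2f_1$ with $f_1$ a unit square. Then $\partial_f(z\clO)\subset z\clO\subset
\partial_f(\clO)$, and $\partial_f$ induces on $k_v$ the map
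$x\mapsto(f_1(0)x)^{1/3}-x$, whose kernel has order~3.
\end{proo}

For $h\in\clO^r$ let $P(h)=\{f\in\clO:\Lambda_h(f)=h\}$. It is either empty or a
coset of $\ker\Lambda_h$.

\begin{lemm}\label{fixedh}
Assume that $e(h)=j<\infty$ and $\tilde h\equiv h\bmod z^{3(j+m)}$ with $m\ge1$.
Then $e(\tilde h)=j$, and some affine automorphism of $F_*\clO$, congruent to the
identity modulo $z^{3m}$, maps $P(\tilde h)$ onto $P(h)$.
\end{lemm}

\begin{proo}
The image of $\Lambda_h$ contains $z^j\clO^r$, and $\Lambda_{\tilde h}-\Lambda_h$
has values in $z^{j+m}\clO^r$. So $\Lambda_{\tilde h}=\Lambda_h\circ(1+\epsilon)$
with $\epsilon$ linear, with values in $z^{3m}\clO$. Likewise
$\tilde h-h=\Lambda_h(b)$ with $b\in z^{3m}\clO$. Take $f\mapsto f+\epsilon(f)-b$.
\end{proo}

Let $\phi:\clO\to[0,1]$ be locally constant. For $h\in\clO^r$ with $W(h)\ne0$ we put
$$
w(h)=q_v^{e(h)}\int_{P(h)}\phi ,
$$
this being 0 if $P(h)$ is empty. By lemma~\ref{fixedh}, $w$ is locally constant.

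\begin{prop}\label{mass}
We have $\displaystyle\int_{W(h)\ne0}w(h)\,dh=\int_\clO\phi(f)\,\iota(f)^r\,df$.
\end{prop}

\begin{proo}
By monotone convergence we may assume that $\phi$ vanishes near~$0$. Let $U_j$ be
the compact open set $\{e(h)\le j\}$, and let $I_m$ be $q_v^{rm}$ times the
integral of $\phi(f)$ over the set of $(f,h)\in\clO\times U_j$ with
$\Lambda_h(f)\equiv h\bmod z^m$. We take $m$ large.

Fix $h\in U_j$. If $P(h)$ is empty, no $f$ satisfies the congruence. Otherwise the
solutions form a coset of measure $q_v^{e(h)-rm}$, lying between $P(h)$ and
$P(h)+z^{3(m-j)}\clO$. Hence $I_m=\int_{U_j}w$.

Now fix $f$ in the support of~$\phi$. By lemma~\ref{fixedf}, the group
$\partial_f^{-1}(z^m\clO)$ has measure $\iota(f)q_v^{-m}$ and lies between $\clK_f$
and $\clK_f+z^m\clO$. Hence $I_m=\int\phi(f)\iota(f)^r\beta_j(f)\,df$, where
$\beta_j(f)$ is the probability that an element of $\clK_f^r$ lies in~$U_j$. By
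lemma~\ref{wronskian}(iii), $W$ vanishes only at the $\bbF_3$-dependent elements of
$\clK_f^r$. These have probability~0 since $\clK_f$ is infinite. So $\beta_j(f)$
increases to~1, and we let $j\to\infty$.
\end{proo}

\section{The counting theorem and the degenerate solutions}

\subsection{Statement}

From now on $M$ has degree~$n$ and $\clL=\Omega\otimes M$, so that $d=n+2\gamma-2$.
We put
$$
N=2n+1-\gamma=\chi(M^2),\qquad \ell=n+\gamma-1=\chi(\clL).
$$
We fix locally constant functions $\phi_v:\clO_v\to[0,1]$, equal to 1 for almost
all~$v$, and write $\Phi(f)=\prod_v\phi_v(f)$. The objects of section~2 at the
place $v$ are denoted $\iota_v$, $P_v$, $w_v$. The symbols $o(\cdot)$ refer to
$n\to\infty$ and are uniform in~$M$.

\begin{theo}\label{count}
For $r=1,2$ we have
$$
\sum_{f\in H^0(M^2)}\Phi(f)\,|\Inj(\bbF_3^r,T(M,f))|
=q^N\Big(\prod_v\int_{\clO_v}\phi_v\,\iota_v^r+o(1)\Big),
$$
and the product converges.
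\end{theo}

The proof ends in~\ref{endproof}. By lemma~\ref{wronskian}(iii) the left-hand side
is the sum, over all $h\in H^0(\clL)^r$ with $W(h)\ne0$, of
$$
\mu(h)=\sum_{f\,:\,\Lambda_h(f)=h}\Phi(f).
$$
In all the sums over $h$ below, it is understood that $W(h)\ne0$. The case $r=1$
is easy.

\begin{lemm}\label{rankone}
If $r=1$ and $n$ is large, then $\mu(h)=q^{N-\ell}\prod_vw_v(h)$ for all $h\ne0$.
\end{lemm}

\begin{proo}
The map of sheaves $\Lambda_h:F_*M^2\to\clL$ has image $\clL(-e(h))$, of which $h$
is a section. Its kernel is $\clN=\clQ^\vee\otimes\clL$, where $\clQ$ is the
quotient of $\clF$ by the saturation of~$h$. Fix an effective divisor~$D$. If
$H^1(\clN(-D))\ne0$, then by Serre duality the rank two bundle $\clQ$ has a line
subbundle of degree $\ge d-O_D(1)$. Thus $\clF$ has an invertible quotient of degree
at most $O_D(1)$, which contradicts (\ref{hom}) for $n$ large. So the solutions $f$
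form a coset of $H^0(\clN)$, which has dimension $N-\ell+\deg e(h)$ and surjects
onto $\clN|_D$. It suffices to choose $D$ such that $\Phi$ is defined modulo~$3D$.
\end{proo}

\subsection{The degenerate solutions}

\begin{lemm}\label{crude}
For any line bundle $\clL$ of degree $d\ge0$, the number of $h\in H^0(\clL)^r$ with
$\deg e(h)=E$ is $O(q^{rd-(3-r)E})$.
\end{lemm}

\begin{proo}
For $r=1$, choose $e$ and then a section of $\clL(-3e)$. For $r=2$, the saturation
$\clS$ of $h:\clO_X^2\to\clF$ is the kernel of a map from $\clF$ onto a line bundle
of degree $d-E+O(1)$. By~(\ref{hom}) there are $O(q^{2d-3E})$ possibilities
for~$\clS$. As $\clS/\clO_X^2$ has length~$E$, we have $h^0(\clS)\le E+2$, which
leaves $O(q^{2E})$ possibilities for~$h$.
\end{proo}

For $r=2$, lemma~\ref{wronskian}(ii) shows that two solutions $f$ differ by
$t^3W(h)$ with $t\in H^0(\Omega^{-1}(e(h)))$. So $\mu(h)\ll q^{\deg e(h)}$, and
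lemma~\ref{crude} only bounds the contribution of each value of $E$ by
$O(q^{2n})$. To do better we use the condition on $\Delta(h)$.

\begin{prop}\label{tail}
For $r=1,2$ and $E_0\ge0$ we have
$\displaystyle\sum_{\deg e(h)\ge E_0}\mu(h)\ll q^{2n}(q^{-E_0/3}+q^{-n/100})$.
\end{prop}

\begin{proo}
We may assume that $\Phi=1$ and that $n$ is large. For $r=1$ the bound follows from
lemmas \ref{rankone} and~\ref{crude}. Let $r=2$. By lemma~\ref{wronskian}(iii) we
must bound the sum of the weights $q^E$, where $E=\deg e(h)$, over the $h$ such that
$W(h)$ and $\Delta(h)$ both vanish on $3e(h)$.

\titre{1st step: the range $E\le d/4$.}

We claim that for $j\ge1$, the set of $h\in\clO_v^2$ such that $z^{3j}$ divides
$W(h)$ and $\Delta(h)$ has measure at most $13j\,q_v^{-5j/2}$. Let
$i=\min(\nu(h_1),\nu(h_2))$. The $h$ with $2i\ge3j$ have measure at most
$q_v^{-3j}$. Fix one of the other values of~$i$, of which there are at most~$2j$.
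At the cost of a factor~2 we assume that $\nu(h_1)=i$. This event has measure at
most $q_v^{-2i}$, and on it $\rho=h_2/h_1=\sum\rho_lz^l$ is uniformly distributed
in~$\clO_v$. We have $W(h)=h_1^2\rho'$ and $\Delta(h)=h_1^4(\rho^3-\rho)$. The
condition on $W$ kills the $\rho_l$ with $3\nmid l$ and $l\le3j-2i$. The condition
on $\Delta$ leaves at most three possibilities for the family of the $\rho_l$ with
$3\mid l$ and $l<3j-4i$. The claim follows, because
$$
2i+\tfrac23(3j-2i)+\tfrac13\max(3j-4i,0)
=\max\big(3j-\tfrac{2i}3,\ 2j+\tfrac{2i}3\big)\ge\tfrac{5j}2 .
$$
Let $e$ be effective of degree $E\le d/4$. The vanishing of $W(h)$ and $\Delta(h)$
on $3e$ depends only on $h$ modulo $3e$, and $H^0(\clL)$ surjects onto $\clL|_{3e}$.
As $13j\le(j+1)^4$, it holds for $O(q^{2d}\tau(e)^4q^{-5E/2})$ pairs~$h$.
Multiplying by $q^E$ and summing over the $e$ of degree $E$, we get $O(q^{2d-E/3})$.

It remains to show that the $h$ with $E>d/4$ contribute $O(q^{2d-d/100})$. Write
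$h=yg$, where $g=(g_1,g_2)$ is a pair of sections without common zero of a line
bundle $\clL'$ of degree $d-j$, and $y$ is a nonzero section of the line bundle
$\clL\otimes\clL'^{-1}$ of degree~$j$. Then
$$
W(h)=y^2W(g),\qquad\Delta(h)=y^4\Delta(g).
$$
There are $O(d)$ possibilities for $\clL'$, and we fix one.

\titre{2nd step: a large common factor, $j\ge d/48$.}

Let $D_1$ be the sum of the simple zeros of $y$ at which $W(g)$ vanishes, and $D_2$
the part of $\dv y$ supported at its multiple zeros. One checks at each place that
$e(h)\le e(g)+D_1+D_2$. For fixed $g$ there are $O_\epsilon(q^{\epsilon d})$
possibilities for~$D_1$. There are $O(q^{j/2})$ possibilities for~$D_2$, since it
is of the form $2D'+3D''$ with $D',D''$ effective. Given $D_1$ and $D_2$, there are
at most $q^{j+1-\deg D_1-\deg D_2}$ sections~$y$. By lemma~\ref{crude} applied
to~$\clL'$, the contribution is
$$
\ll_\epsilon\ q^{3j/2+\epsilon d}\sum_gq^{\deg e(g)}
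\ \ll\ d\,q^{2d-j/2+\epsilon d}\ \le\ d\,q^{2d-d/96+\epsilon d}.
$$

\titre{3rd step: a small common factor, $j<d/48$.}

Put $m=d-j$. Let $e^*$ be the largest divisor such that $W(g)$ and $\Delta(g)$
vanish on $3e^*$, and $E^*$ its degree. Then $e(h)\le e^*+2\dv y$, so that
$$
E-2j\le E^*\le\tfrac23m+O(1).
$$
The four factors $g_1$, $g_2$, $g_2-g_1$, $g_2+g_1$ of $\Delta(g)$ are nonzero and
have pairwise disjoint zeros. Hence $e^*=e_1+e_2+e_3+e_4$, where the $i$-th factor
vanishes on $3e_i$. The group ${\rm GL}_2(\bbF_3)$ permutes the factors
transitively up to sign. At the cost of a constant we may therefore assume that
$E_1=\deg e_1$ is at least $E^*/4$. Then
$E'=E^*-E_1\le\frac34E^*\le\frac m2+O(1)$.

Given the four degrees, there are $O(q^{E^*})$ choices for the $e_i$, then
$O(q^{m-3E_1})$ choices for~$g_1$. Now $g_2$ is determined modulo $3(e_2+e_3+e_4)$,
which leaves $O(q^{m-3E'}+1)$ choices. There are $O(q^j)$ sections~$y$, and the
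weight is at most $q^{E^*+2j}$. The product of these bounds is
$$
\ll q^{3j}\big(q^{2m-E^*}+q^{m+2E'-E_1}\big)\ll q^{3j+2m-E^*/4}
\le q^{2d+3j/2-d/16}\le q^{2d-d/32},
$$
where we used $E^*>d/4-2j$. There are $O(d^4)$ choices for the degrees, and the
proposition follows.
\end{proo}

\section{Solutions with a given degeneracy divisor}

\subsection{An exponential sum}

In the next lemma $R=R'\times R''$ is a finite commutative ring, and $x=x'+x''$
denotes the corresponding decomposition of an element.

\begin{lemm}\label{kloosterman}
Assume that $R''$ is a product of fields, each with at least $Q\ge3$ elements. Let
$\theta$ be an additive character of $R$ which is nontrivial on each of these
fields. Let $\sigma:R\to R$ be an additive map, and $Z=\{x\in R':\sigma(x)''=0\}$.
Then for all functions $\xi',\xi''$ of absolute value at most~$1$,
$$
\Big|\,\bbE_{b\in R^\times}\ \xi'(b')\,\xi''(b'')\,\theta\big(\sigma(b)/b\big)\Big|^2
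\le\frac{|Z|}{|R'^\times|}+\frac3{\sqrt Q}\,.
$$
\end{lemm}

\begin{proo}
The factors $\theta(\sigma(b')'/b')$ and $\theta(\sigma(b'')''/b'')$ can be absorbed
in $\xi'$ and~$\xi''$. By the Cauchy--Schwarz inequality in~$b''$, the left-hand side
is at most
$$
\bbE_{b_1,b_2\in R'^\times}\Big|\,\bbE_{x\in R''^\times}\
\theta\big(\sigma(x)'(b_1^{-1}-b_2^{-1})\big)\,
\theta\big(\sigma(b_1-b_2)''/x\big)\Big| .
$$
The first factor is an additive character of~$x$. So the inner average is a product
of normalized Kloosterman sums, one for each field. If $b_1-b_2\notin Z$, then for
one of the fields, say with $Q_1$ elements, the character of $1/x$ is nontrivial.
By Weil's bound~\cite{We1} this factor is at most
$2\sqrt{Q_1}/(Q_1-1)\le3/\sqrt Q$, and the others are at most~1. The probability
that $b_1-b_2\in Z$ is at most $|Z|/|R'^\times|$.
\end{proo}

\subsection{Equidistribution}

For $r=2$ the analogue of lemma~\ref{rankone} cannot be expected for each~$h$, but
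it holds on average.

\begin{prop}\label{equi}
Let $r=2$ and fix an effective divisor~$e$. Then
$$
\sum_{e(h)=e}\mu(h)=q^{N-2\ell}\sum_{e(h)=e}\ \prod_vw_v(h)+o(q^{2n}).
$$
\end{prop}

\begin{proo}
Here the constants may depend on $e$ and on the~$\phi_v$. Note that
$N-2\ell=3-3\gamma$, so each $h$ contributes $O(1)$ to both sides. We fix a
nonempty finite set of places~$S$, containing the support of $e$ and the places
where $\phi_v\ne1$, such that the ring $B=\clO(X-S)$ is principal.

\titre{1st step: Poisson summation.}

Let $e(h)=e$ and $W=W(h)$. Let $u$ be a rational section of $\clL$ such that
$$
\alpha=C(Wu)=\det(h_1,h_2,u)
$$
is nonzero; this is a rational section of $\Omega\otimes\clL$. As $h_1,h_2,u$ is a
basis of the generic fibre of~$\clF$, there is a unique rational section $f^\circ$
of $M^2$ with $\Lambda_h(f^\circ)=h$ and $C(f^\circ u)=0$. Over $K$ or $K_v$, the
solutions of $\Lambda_h(f)=h$ are the $f=f^\circ+t^3W$ with $t$ a vector field, and
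then $t=C(fu)/\alpha$. The set $P_v(h)$, if nonempty, corresponds to a coset of the
completed stalk of $\clN=\Omega^{-1}(e)$.

We apply the adelic Poisson formula (\cite{We2}, chap.~VII, \S2) to the function
$\prod_v\phi_v(f^\circ+t_v^3W)$, each $\phi_v$ being extended by zero outside~$\clO_v$.
For the residue pairing, the orthogonal of the rational vector fields is the space
of rational quadratic differentials~$\lambda$. As $\chi(\clN)=N-2\ell+\deg e$, we get
$$
\mu(h)=q^{N-2\ell+\deg e}\sum_\lambda\prod_vG_v(h,\lambda),\qquad
G_v(h,\lambda)=\int_{P_v(h)}\phi_v(f)\,
\psi\Big(\Res_v\frac{\lambda\,C(fu)}\alpha\Big)\,df .
$$
The term $\lambda=0$ is $q^{N-2\ell}\prod_vw_v(h)$. Let $D$ be a divisor supported on
$S$ such that $\Phi$ is defined modulo $3D$. Then only the $\lambda$ in the finite
set $H^0(\Omega^2(D))$ contribute, and this set does not depend on $h$ or~$M$. We
fix such a $\lambda\ne0$. We have to show that $\sum_h\prod_vG_v(h,\lambda)=o(q^{2d})$,
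for a choice of $u$ which will depend only on~$h_1$.

\titre{2nd step: coordinates attached to $h_1$.}

Fix $h_1\ne0$. We may assume that $e(h_1)\le e$, for otherwise there is no $h_2$
with $e(h)=e$. The saturation $\clS_1\subset\clF$ of $h_1$ is then
$\clO_X(e(h_1))$, and $h_1$ generates it outside~$S$. By Riemann--Roch, we can
choose an exact sequence
$$
0\to\clA\to\clF/\clS_1\to\clB\to0
$$
where $\clA,\clB$ are line bundles and $\deg\clA\ge\deg\clB-O(1)$. Let $\clS_0$ be
the kernel of $\clF\to\clB$. It is an extension of $\clA$ by $\clS_1$, so
$h^1(\clS_0)=O(1)$.

We may assume that $\deg\clB\ge2d/5$. Indeed, by~(\ref{hom}) the bundle $\clF$ has
$O(q^{d/5})$ invertible quotients of smaller degree. The kernel of each has
$O(q^{2d/3})$ sections, because it has rank~2 and no nonzero section vanishing on a
divisor of degree $>d/3$. So only $O(q^{13d/15})$ sections $h_1$ are discarded.

Complete $h_1$ to a basis $(h_1,u)$ of $\clS_0$ over~$B$, and then to a basis
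$(h_1,u,\tilde u)$ of~$\clF$. Any $h_2\in H^0(\clF)$ is written
$$
h_2=c^3h_1+b^3u+a^3\tilde u,\qquad a,b,c\in B .
$$
The element $a$ represents the image $\mathbf a$ of $h_2$ in $H^0(\clB)$, and outside
$S$ the section $\alpha$ is $a$ times a generator. The condition that $e_v(h)=0$ for
all $v\notin S$ means that $a$ and $b$ are coprime.

\titre{3rd step: the factorization of $a$.}

Let $J$ be an integer. For $a\ne0$ write $a=a'a''$, where $a'$ collects the primes of
degree at most $d^{2/3}$ and $a''$ the others. We say that $\mathbf a\ne0$ is
\emph{good} if
\begin{itemize}
\item[(a)] its order at each place of $S$ is at most $J$;
\item[(b)] $a'$ has a prime factor of degree at least $d^{1/2}$, and $\deg a'\le d^{5/6}$;
\item[(c)] $a''$ is squarefree, and $\lambda h_1$ vanishes at none of its prime factors.
\end{itemize}
Take $\mathbf a$ uniformly in $H^0(\clB)$. It is nonzero and vanishes on a given
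divisor of degree $j$ with probability $O(q^{-j})$; if $j\le d/3$, it vanishes there
with probability exactly $q^{-j}$. So (a) and (c) fail with probability
$O(q^{-J})+o(1)$. The number of zeros of degree between $d^{1/2}$ and $d^{2/3}$ is a
sum of pairwise independent indicators, with mean $\sim\frac16\log d$, and the mean
of $\deg a'$ is $O(d^{2/3})$. By the inequalities of Chebyshev and Markov, (b) fails
with probability $o(1)$.

The image of $H^0(\clF)$ in $H^0(\clB)$ has bounded index. Hence the proportion of
the $h_2$ for which $\mathbf a$ is not good is also $O(q^{-J})+o(1)$. We now fix a
good~$\mathbf a$, so that $h_2$ runs through a coset of $H^0(\clS_0)$ and $\alpha$ is
fixed. For $d$ large we have
\begin{equation}\label{long}
\deg a''\ge 2d/5-d^{5/6}-O(J)>d/3 .
\end{equation}
It is enough to show that, for fixed~$J$, the sum over this coset is
$o(|H^0(\clS_0)|)$ uniformly; we then let $J\to\infty$.

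\titre{4th step: the local factors.}

Let $v\in S$. We set $G_v=0$ when $e_v(h)\ne e_v$. Choose $u_v$ in the stalk of
$\clS_0$ lifting a generator of~$\clA$, and write $u=c_v^3h_1+b_v^3u_v$ with
$b_v,c_v\in K$. For $f\in P_v(h)$ we have
$$
\frac{C(fu)}\alpha=\frac{c_vh_1}\alpha+\frac{C(fu_v)}{\det(h_1,h_2,u_v)} .
$$
The first term is constant on our coset. So is the last denominator, whose valuation
$e_v(h_1)+\nu(\mathbf a)$ is at most $e_v+J$. By lemma~\ref{fixedh}, $G_v$ depends
only on $h_2$ modulo $z^{O_J(1)}$. Therefore $\prod_{v\in S}G_v$ is a combination of
$O_J(1)$ additive characters of~$h_2$, with coefficients of absolute value at most~1.

Let $v\notin S$. If $v\nmid a$ then $G_v=1$. If $v\mid a$, each $f\in P_v(h)$ satisfies
$$
h_2=C(fh_2)=c\,h_1+b\,C(fu)+a\,C(f\tilde u),
$$
so that $C(fu)\equiv(c^3-c)b^{-1}h_1+b^2u$ modulo~$a$. Put $R=B/aB$, and define two
additive characters of $R$ by
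$$
\theta(x)=\psi\Big(\sum_{v\mid a}\Res_v\frac{x\lambda h_1}\alpha\Big),\qquad
\theta_0(x)=\psi\Big(\sum_{v\mid a}\Res_v\frac{x\lambda u}\alpha\Big).
$$
We obtain
$$
\prod_{v\notin S}G_v=\theta\big((c^3-c)/b\big)\,\theta_0(b^2).
$$
We have $R=R'\times R''$ with $R'=B/a'B$ and $R''=B/a''B$. By~(c), $R''$ is a product
of fields and $\theta$ is nontrivial on each of them.

\titre{5th step: the cancellation.}

The coordinate $b$ defines an additive map $H^0(\clS_0)\to H^0(\clA)\to R$. Its image
$\Gamma$ has bounded index, because $h^1(\clS_1)=O(1)$ and
$\deg\clA\ge\deg a-O(1)$. Choose a subgroup $V\subset H^0(\clS_0)$ mapping
isomorphically onto~$\Gamma$. On $V$ the class of $c$ in $R$ is an additive function
of $b\in\Gamma$, which we extend to an additive map $\rho:R\to R$. Put
$\sigma(b)=\rho(b)^3-\rho(b)$; this map is additive too.

We cut our coset into cosets of~$V$. On each of them $b$ runs once through a coset
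of~$\Gamma$, and $c=c_0+\rho(b)$ in $R$ for some constant~$c_0$. The indicator of a
coset of $\Gamma$ is an average of additive characters, multiplied by constants of
absolute value~1. Additive characters of~$b$, as well as $\theta((c_0^3-c_0)/b)$ and
$\theta_0(b^2)$, are of the form $\xi'(b')\xi''(b'')$. So the sum over a coset of $V$
is at most $O_J(|V|)$ times the largest of the averages in lemma~\ref{kloosterman},
and we can take $Q=q^{d^{2/3}}$ there.

It remains to bound the subgroup $Z$ of that lemma. An element of $Z\cap\Gamma$ is the
image of a section $g=c^3h_1+b^3u$ in $V$ such that $a''$ divides $b$ and $c^3-c$.
Since $a''$ is squarefree with at most $d^{1/3}$ prime factors, there are at most
$3^{d^{1/3}}$ possibilities for $c$ modulo~$a''$, hence for $g$ modulo~$a''^3$. But
$g$ is a section of~$\clL$, of degree~$d$, so by~(\ref{long}) it is determined by its
class modulo~$a''^3$. Thus $|Z|\ll3^{d^{1/3}}$, whereas $|R'^\times|\ge q^{d^{1/2}}-1$
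by~(b). The bound of lemma~\ref{kloosterman} tends to~0, as desired.
\end{proo}

\subsection{End of the proof of theorem~\ref{count}}\label{endproof}

Put $\delta_v(j)=\int_{e_v(h)=j}w_v(h)\,dh$. If $\phi_v=1$, then $w_v=1$ on the set
where $e_v(h)=0$, so $\delta_v(0)$ is the probability that $r$ vectors of $k_v^3$ are
independent. Thus $\delta_v(0)=1-O(q_v^{-2})$. We claim that for fixed~$e$,
\begin{equation}\label{euler}
\sum_{e(h)=e}\ \prod_vw_v(h)=q^{r\ell}\Big(\prod_v\delta_v(e_v)+o(1)\Big).
\end{equation}
Let $S$ be the set of places of degree at most~$m$, with $m$ large. For $n$ large,
$H^0(\clL)$ surjects onto $\clL|_D$ for any fixed~$D$. So the sum of
$\prod_{v\in S}w_v(h)$ over the $h$ such that $e_v(h)=e_v$ for $v\in S$ is exactly
$q^{r\ell}\prod_{v\in S}\delta_v(e_v)$. Each term is at most $q^{\deg e}$. The terms
with $e(h)\ne e$ have $\deg e(h)>m$, and there are $O(q^{rd-m})$ of them by
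lemma~\ref{crude}. Letting $m\to\infty$ gives~(\ref{euler}).

With lemma~\ref{rankone} or proposition~\ref{equi}, we see that
$q^{-N}\sum_{e(h)=e}\mu(h)$ tends to $\prod_v\delta_v(e_v)$.
Proposition~\ref{tail} shows that these limits have a finite sum over~$e$, and that
this sum is the limit of $q^{-N}\sum_h\mu(h)$. Finally, by proposition~\ref{mass},
$$
\sum_e\prod_v\delta_v(e_v)=\prod_v\sum_{j\ge0}\delta_v(j)
=\prod_v\int_{\clO_v}\phi_v\,\iota_v^r . \eqno\square
$$

\section{Class groups and the fibre at 3}

\subsection{The moments}

Fix a finite set $S$ of places of~$K$, and for each $v\in S$ an \'etale quadratic
$K_v$-algebra~$L_v$. Let $\Sigma\subset S$ be a set of $s\ge0$ places at which $L_v$
is split. We denote by $\bbE_n$ the average over the quadratic extensions $L/K$ with
discriminant of degree $2n$ such that $L\otimes K_v\simeq L_v$ for all $v\in S$.

\begin{theo}\label{main}
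For $r=1,2$ we have
$$
\lim_{n\to\infty}\bbE_n\,|\Sur(A_\Sigma(L),(\bbZ/3\bbZ)^r)|=3^{-rs}.
$$
Equivalently, $\bbE_n|A_\Sigma(L)|\to1+3^{-s}$ and
$\bbE_n|A_\Sigma(L)|^2\to1+4\cdot3^{-s}+9^{-s}$.
\end{theo}

\begin{proo}
We first bound the contribution of the $f$ with a multiple zero of large degree.
Proposition~\ref{tail} with $E_0=0$ gives, for every line bundle~$M$,
$$
\sum_{0\ne f\in H^0(M^2)}|T(M,f)|^2\ll q^{2\deg M}.
$$
Assume that $f=z^2f_1$ at~$v$, that is, $f$ is a section of $M(-v)^2$. Any
$h\in T(M,f)$ satisfies $h(0)^3=f_1(0)h(0)$ at~$v$, so $h(0)$ takes at most three
values. The $h$ with $h(0)=0$ form $T(M(-v),f)$. Hence $|T(M,f)|\le3\,|T(M(-v),f)|$,
and the sum of $|T(M,f)|^2$ over the $f\ne0$ having a multiple zero of degree $>m$ is
\begin{equation}\label{sieve}
\ll\sum_{\deg v>m}q^{2\deg M-2\deg v}\ll q^{2\deg M-m}.
\end{equation}

For each place define a compact open set $U_v\subset\clO_v$ as follows. For
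$v\in\Sigma$ it is $z^2\clO_v^{\times2}$. For $v\in S-\Sigma$ it is the set of $f$ with
$\nu(f)\le1$ and $K_v[y]/(y^2-f)\simeq L_v$. For $v\notin S$ it is the set of $f$ with
$\nu(f)\le1$. The product $\varpi$ of the measures of the $U_v$ is positive. The
extensions we average over correspond to the $M\in\Pic^n(X)$ and the sections $f$ of
$M(\Sigma)^2$ which lie in all the~$U_v$.

Apply theorem~\ref{count} to $M(\Sigma)$, with $\phi_v$ the indicator of $U_v$ for
$\deg v\le m$, and $\phi_v=1$ otherwise. The theorem holds trivially for $r=0$ as
well. By lemma~\ref{fixedf}, on $U_v$ we have $\iota_v=3$ if $v\in\Sigma$ and
$\iota_v=1$ if not. The factors with $\deg v>m$ are at least~1 and form the tail of a
convergent product. Using~(\ref{sieve}) and letting $m\to\infty$, we get for $r=0,1,2$
$$
\sum_{f\in\prod U_v}|\Inj(\bbF_3^r,T(M(\Sigma),f))|
=|H^0(M(\Sigma)^2)|\,\big(3^{rs}\varpi+o(1)\big).
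$$
We divide by the case $r=0$. With $\eta=|A_\Sigma(L)|$, lemma~\ref{dictionary} turns
this into
$$
\bbE_n(3^s\eta-1)\to3^s,\qquad\bbE_n(3^s\eta-1)(3^s\eta-3)\to9^s .
$$
The limits of $\bbE_n\eta$ and $\bbE_n\eta^2$ follow. The numbers of surjections are
$\eta-1$ and $(\eta-1)(\eta-3)$, whence the theorem.
\end{proo}

\begin{coro}\label{proportion}
As $n\to\infty$, the proportion of the $L$ with $A_\Sigma(L)\ne0$ lies between
$$
\frac1{2\cdot3^s}-\frac1{16\cdot9^s}-o(1)\qquad\mbox{and}\qquad\frac1{2\cdot3^s}+o(1).
$$
The proportion with $A_\Sigma(L)\simeq\bbZ/3\bbZ$ is at least
$\frac1{2\cdot3^s}-\frac1{12\cdot9^s}-o(1)$.
\end{coro}

\begin{proo}
For $\eta$ a power of 3 one has
$$
\frac{\eta-1}2-\frac{(\eta-1)(\eta-3)}{16}\le{\bf 1}_{\eta>1}\le\frac{\eta-1}2,
\qquad\frac{\eta-1}2-\frac{(\eta-1)(\eta-3)}{12}\le{\bf 1}_{\eta=3}\,.
$$
Take averages and apply the theorem.
\end{proo}

The figures of the introduction are the cases $s=0$ and $s=1$, the latter with
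$K=k(x)$ and $\Sigma=\{\infty\}$.

\subsection{The points of the Hurwitz stack}

Let $V=(\bbZ/3\bbZ)^2$ and $G=V\rtimes\{\pm1\}$. Let $\clH_n$ be the stack over
$\bbZ[1/2]$ of smooth, geometrically connected $G$-covers of $\bbP^1$, branched over
an \'etale divisor of degree $2n$, with inertia groups of order~2. Isomorphisms are
equivariant and induce the identity on~$\bbP^1$. As $G$ has trivial centre, the objects
have no nontrivial automorphism.

\begin{coro}\label{hurwitz}
For every power $q$ of $3$, we have $|\clH_n(\bbF_q)|=(1-q^{-2}+o(1))\,q^{2n}$ as
$n\to\infty$.
\end{coro}

\begin{proo}
Let $K=k(x)$. A point of $\clH_n(k)$ is a conjugacy class of surjections $\Gal_K\to G$
with inertia groups of order at most~2, whose quadratic subfield $L$ has discriminant
of degree~$2n$. Geometric connectedness is automatic, since $G$ has abelianization
$\{\pm1\}$ and $L$ is ramified. Fix~$L$. As $|V|$ is odd, restriction to $\Gal_L$
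identifies these classes with the unramified surjections $\Gal_L\to V$ on which the
involution acts by~$-1$, taken up to sign. By class field theory there are
$\frac12|\Sur(A(L),V)|$ of them. For $n\ge2$ there are $(1-q^{-2})q^{2n}$ reduced
divisors of degree $2n$ on $\bbP^1$, and two fields $L$ for each one. We conclude by
theorem~\ref{main} with $S=\emptyset$.
\end{proo}

\end{document}
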